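\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exa}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\GL}{GL}

\title{A categorification of real-rootedness for chordal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The chromatic polynomial of a chordal graph has only real roots. We lift
this fact to graph homology: every minor of the Toeplitz matrix of the
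homology groups is a genuine representation of the automorphism group.
The minors of size two prove the equivariant log-concavity conjecture of
Gedeon, Proudfoot and Young for chordal graphs and their automorphisms.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Following Khovanov's work on the Jones polynomial \cite{Kh}, homology
theories were found for the chromatic polynomial by Helme-Guizon and Rong
\cite{HR}, and for the Tutte polynomial by Jasso-Hernandez and Rong
\cite{JR}. These homology groups carry an action of the automorphism
group of the graph. For the simplest choice of coefficients in \cite{JR},
they form the Orlik--Solomon algebra, and each coefficient of the
chromatic polynomial is replaced by one representation.

One would like the known inequalities between the coefficients to lift as
well. Huh \cite{Huh} proved that the coefficients are log-concave.
Gedeon, Proudfoot and Young \cite[Conjecture 5.3]{GPY} conjectured the
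corresponding inclusions of representations for Orlik--Solomon algebras,
and proved them for uniform matroids. Matherne, Miyata, Proudfoot and
Ramos \cite{MMPR} extended the conjecture to the commutative analogues of
these algebras. For complete graphs they verified both versions by
computer up to degree $14$, and Homan \cite{Ho} reached degree $19$.

For a chordal graph the coefficients satisfy many more inequalities. The
roots are real, and so all minors of the Toeplitz matrix of the unsigned
coefficients are nonnegative \cite{ASW}. Log-concavity concerns only the
minors of size two. In this paper we show that \emph{for every chordal
graph, every minor of every size is a genuine representation of the
automorphism group}. Equivalently, the $m$-th tensor power of the homology
admits an action of $\GL_m$ commuting with the automorphisms. This applies
in particular to the cohomology of the configuration spaces of $\R^D$ for
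all $D\geq2$. Equivariant positivity of Toeplitz minors has been
considered for other algebras by Angarone, Nathanson and Reiner
\cite{ANR} and by Sam and VandeBogert \cite{SV}.

The theorem is stated in Section \ref{sec2}. In Section \ref{sec3} we
reduce it to a statement about cliques, and take the plethystic logarithm
of the resulting generating function. Its characters are supported on
permutations whose cycles all have the same length, and they are graded by
a number which we call the rank. Rank zero is treated in Section
\ref{sec4} by evaluating Schur functions at roots of unity. In Section
\ref{sec5} we show that in positive rank the identity outweighs all other
permutations. Section \ref{sec6} contains a converse and an application to
pure braids, and Section \ref{sec7} contains examples. No computer
calculation is needed.

\section{The homology groups}\label{sec2}

Let $G$ be a finite simple graph with chromatic polynomial $\chi_G$. Fix
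$D\geq2$ and put $\eps=(-1)^{D-1}$. As in \cite{EH}, let $\Conf_G(\R^D)$
be the space of maps $V(G)\to\R^D$ which take distinct values on adjacent
vertices. We set
\[ \HH^i(G)=H^{(D-1)i}(\Conf_G(\R^D);\C). \]
For even $D$ this is the Orlik--Solomon algebra of $G$, and for od $D$ it
is the Cordovil algebra.

For even $D$ these are also the groups of \cite[Section 4]{JR}, tensored
with $\C$, for the non-unital ring $A=\Z x$ with $x^2=0$, the module
$B=\Z$ and $f_k=\mathrm{id}$. Indeed, that complex is dual to the relative
atomic complex, whose homology is the Orlik--Solomon algebra \cite{Yu},
and representations defined over $\mathbb Q$ are self-dual.

We need three known facts. Throughout, $\mu$ is the M\"obius function.
\begin{itemize}
\item[(F1)] The cohomology ring of $\Conf_G(\R^D)$ is generated by one
class in $\HH^1(G)$ for each edge, pulled back from that edge, and
$\sum_i(-1)^i\dim\HH^i(G)\,x^{|V(G)|-i}=\chi_G(x)$. See \cite{OS} and
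\cite[Corollary 5.6]{dLS}.
\item[(F2)] $\HH(K_{p+n})$ is a free module over $\HH(K_p)$ \cite{Co}.
\item[(F3)] If $\sigma\in S_n$ has $k_d$ cycles of length $d$, then
\cite{Le,SW}
\[ \sum_i \operatorname{tr}(\sigma\,|\,\HH^i(K_n))(\eps t)^i=
\prod_{d\geq1}\prod_{j=0}^{k_d-1}
\Big(\sum_{r\mid d}\mu(r)t^{d-d/r}+\eps jd\,t^d\Big). \]
\end{itemize}

Let $V=\bigoplus_{i\ge0}V^i$ be a graded representation of a finite group
$\Gamma$, with $V^0=\C$ trivial and each $V^i$ of finite dimension. Call
$V$ \emph{totally positive} if every minor of the matrix $(V^{j-i})$,
computed in the representation ring of $\Gamma$, is the class of a
representation (possibly zero).

\begin{lemma}\label{equiv}
$V$ is totally positive if and only if, for every $m$, the space
$V^{\otimes m}$ has a polynomial action of $\GL_m(\C)$ which commutes with
$\Gamma$ and has $V^{i_1}\otimes\cdots\otimes V^{i_m}$ as its weight space
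of weight $(i_1,\dots,i_m)$.
\end{lemma}

\begin{proof}
Put $V(t)=\sum V^it^i$. The Cauchy and Jacobi--Trudi identities give
\[ V(t_1)\cdots V(t_m)=\sum_\lambda s_\lambda(t_1,\dots,t_m)
\det(V^{\lambda_i-i+j}). \]
So the actions exist exactly when all these determinants are
representations. Any other minor is a skew Jacobi--Trudi determinant,
which is a sum of such determinants by the Littlewood--Richardson rule.
\end{proof}

A graph is \emph{chordal} if it has no induced cycle of length four or
more. Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a chordal graph and let $D\geq2$.

{\rm(a)} $\HH(G)$ is a totally positive representation of $\Aut(G)$.

{\rm(b)} For every $m$, the $\Z^m$--grading of $\HH(G)^{\otimes m}$ comes
from an action of $\GL_m(\C)$ which commutes with $\Aut(G)$.

{\rm(c)} If $i\leq j\leq k\leq l$ and $i+l=j+k$, then
$\HH^i(G)\otimes\HH^l(G)$ is isomorphic to a subrepresentation of
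$\HH^j(G)\otimes\HH^k(G)$.
\end{theorem}

Parts (a) and (b) are equivalent by Lemma \ref{equiv}, and (c) is the case
of minors of size two. The proof occupies the next three sections.

\section{The generating function}\label{sec3}

\subsection{Algebra background}
We use \cite{Mac} for symmetric functions. Fix $m$. Let $\mathcal R$ be
the tensor product, over $\mathbb Q$, of the ring of symmetric polynomials
in $t_1,\dots,t_m$ and the ring of symmetric functions in a second
alphabet. The power sums of the second alphabet are written
$P=P_1,P_2,\dots$. Products of two Schur functions, one in each alphabet,
form a basis of $\mathcal R$.

Write $f\preceq f'$ if $f'-f$ has nonnegative coefficients in this basis.
Let $|f|$ be obtained from $f$ by taking the absolute value of each
coefficient. Then $|f+f'|\preceq|f|+|f'|$, $|ff'|\preceq|f||f'|$ and
$|P_j|\preceq P^j$.

Put $E(x)=\prod_i(1+xt_i)=\sum_be_bx^b$. The dual Cauchy identity reads
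\begin{equation}\label{cauchy}
E(x_1)\cdots E(x_n)=\sum_\lambda s_{\lambda'}(t)\,s_\lambda(x_1,\dots,x_n).
\end{equation}
Define $g_a\in\mathcal R$ by
\[ E(P+u)=\sum_ag_au^a,\qquad\text{that is,}\qquad
g_a=\sum_{b}\binom baP^{b-a}e_b. \]
We give $t_i$ the \emph{weight} $1$ and $P_j$ the weight $-j$, so that
$g_a$ has weight $a$.

\begin{lemma}\label{balance}
If $1\leq a\leq b$, then $g_{a-1}g_{b+1}\preceq g_ag_b$ and
$e_{a-1}e_{b+1}\preceq e_ae_b$.
\end{lemma}

\begin{proof}
The element $g_ag_b-g_{a-1}g_{b+1}$ is the coefficient of $s_{(b,a)}(u,v)$
in $E(P+u)E(P+v)$. By \eqref{cauchy}, it suffices to see that each
$s_\lambda(P+u,P+v)$ is a nonnegative combination of terms
$P^is_\nu(u,v)$. It is a power of $P^2+P(u+v)+uv$ times a polynomial
$h_j(P+u,P+v)=\sum_i\binom{j+1}{i+1}P^{j-i}h_i(u,v)$, so this is clear.
For the second claim, set $P=0$.
\end{proof}

A sequence of integers is \emph{balanced} if its terms differ by at most
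one. Let $B_N(s)$ be the product of $N$ factors $g_a$ whose indices are
balanced and have sum $s$. By Lemma \ref{balance}, every product of $N$
factors $g_a$ with index sum $s$ is $\preceq B_N(s)$.

\subsection{Reduction to cliques}
Let $\HH_{p,n}$ be the quotient of $\HH(K_{p+n})$ by the ideal generated
by $\HH^1(K_p)$. This is a graded representation of $S_p\times S_n$. By
(F2) we have $\HH(K_{p+n})\cong\HH(K_p)\otimes\HH_{p,n}$, and so
$\dim\HH_{p,n}=(p+n)!/p!$.

\begin{proposition}\label{reduction}
If every $\HH_{p,n}$ is totally positive, then Theorem \ref{main} holds.
\end{proposition}

\begin{proof}
We use induction on the number of vertices. Let $S$ be the set of vertices
whose neighbours form a clique. It is invariant under $\Aut(G)$, and it is
nonempty when $G$ is nonempty \cite{Di}. Two adjacent vertices of $S$ have
the same closed neighbourhood. Hence each component $C$ of the subgraph
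induced on $S$ is a clique, its vertices have the same set $N_C$ of
neighbours outside $S$, and $N_C\cup C$ is a clique. Every edge lies in
$G-S$ or in one of these cliques.

By (F1), the graded tensor product $Q=\bigotimes_C\HH_{|N_C|,|C|}$ maps
onto the quotient of $\HH(G)$ by the ideal generated by $\HH^1(G-S)$.
Choosing an equivariant graded section of that quotient, we obtain an
equivariant surjection $\HH(G-S)\otimes Q\to\HH(G)$. It is an isomorphism,
because the formula
$\chi_G(x)=\chi_{G-S}(x)\prod_C\prod_{j=0}^{|C|-1}(x-|N_C|-j)$ at $x=-1$
shows that the dimensions agree.

For each $(p,n)$, choose an action of $\GL_m$ on $\HH_{p,n}^{\otimes m}$
as in Lemma \ref{equiv}. This gives an action on
$Q^{\otimes m}\cong\bigotimes_C\HH_{|N_C|,|C|}^{\otimes m}$. The group
$\Aut(G)$ acts here through the groups $S_p\times S_n$ and by permuting
isomorphic factors, with Koszul signs if $D$ is even. These signs depend
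only on the total degree in each factor, which $\GL_m$ preserves. So the
two actions commute. Now take the tensor product with the action on
$\HH(G-S)^{\otimes m}$ given by induction.
\end{proof}

\subsection{The logarithm}
Let $\Phi(u)=\sum_a\phi_au^a$ and $\theta=z\,d/dz$. Define polynomials
$R_k(\Phi;c)$ in $c$ and the $\phi_a$ by requiring that
$R=\sum_{k\geq1}R_k(\Phi;c)z^k$ satisfy
\begin{equation}\label{ode}
R=z\sum_a\phi_a\,(c\theta+R)^a\,1 .
\end{equation}
For quadratic $\Phi$ this is a Riccati equation, of a kind familiar from
the enumeration of rooted hypermaps; see for instance \cite{CK}.

\begin{lemma}\label{trees}
{\rm(a)} $\displaystyle\log\sum_{k\ge0}\frac{z^k}{c^kk!}
\prod_{j=0}^{k-1}\Phi(jc)=\sum_{k\ge1}\frac{z^k}{ck}R_k(\Phi;c)$.

{\rm(b)} $R_k(\Phi;c)$ is a sum, over rooted plane trees with $k$
vertices, of a product of one factor for each vertex. A leaf gives
$\phi_0$. A vertex with $s\geq1$ children gives
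$\sum_{a\geq s}\phi_ac^{a-s}h_{a-s}(\sigma_1,\dots,\sigma_s)$, where
$\sigma_i$ is the number of vertices in the subtrees of its last $i$
children.

{\rm(c)} $R_k(\Phi;0)=\frac1k[u^{k-1}]\Phi(u)^k$.
\end{lemma}

\begin{proof}
The series $Y$ under the logarithm satisfies
$c\theta Y=z\Phi(c\theta)Y$. Dividing by $Y$ shows that $c\theta\log Y$
solves \eqref{ode}, which is (a). For (b), expand $(c\theta+R)^a1$ and
note that each $\theta$ multiplies by the degree in $z$ of what stands to
its right. Part (c) is Lagrange inversion.
\end{proof}

By (b), $R_k(\Phi;c)$ is a sum of monomials
$c^\beta\phi_{a_1}\cdots\phi_{a_k}$ with
\begin{equation}\label{monomial}
a_1+\dots+a_k=k-1+\beta,\qquad a_v=0\text{ for at least one }v.
\end{equation}
We write simply $R_k$ for the value at $\phi_a=g_a$, $c=1$.

For $\ell\geq1$, let $r$ range over the squarefree divisors $r>1$ of
$\ell$. Put $\delta_r=\ell-\ell/r$, so that $\ell/2\leq\delta_r<\ell$.
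With indeterminates $w_r$, set
\[ \Phi_\ell(u)=\prod_{i=1}^m\Big(1+\sum_rw_rt_i^{\delta_r}
+\big(u+\eps P_\ell+\eps\sum_rw_rP_{\ell/r}\big)t_i^\ell\Big). \]
For $d\mid\ell$, let $\Phi_{\ell,d}$ be obtained by setting $w_r=\mu(r)$
if $r\mid d$, and $w_r=0$ otherwise.

Let $z_1,z_2,\dots$ be the power sums of a third alphabet, used for the
Frobenius characteristic of $S_n$. Define
\begin{equation}\label{Ln}
L_n=\frac1n\sum_{\ell k=n}\eps^{k-1}z_\ell^k\,\Theta_{\ell,k},\qquad
\Theta_{\ell,k}=\sum_{d\mid\ell}\mu(\ell/d)R_k(\Phi_{\ell,d};\eps d).
\end{equation}
Let $L_n^+$ be the result of replacing every $t_i$ by $\eps t_i$ in $L_n$.
By \eqref{monomial}, the term $\ell=1$ of $L_n^+$ is $z_1^nR_n/n$.

\begin{theorem}\label{positive}
For all $n\geq1$, $L_n^+$ is a nonnegative combination of products of
Schur functions in the three alphabets.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{positive}]
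Fix $p$. Specialize $P_j$ to the class function on $S_p$ which counts the
fixed points of the $j$-th power of a permutation. Schur functions of the
second alphabet then become Schur functors of $\C^p$, and
$\sum_{r\mid d}\mu(r)P_{d/r}$ counts the points on cycles of length $d$.

Let $F$ be the sum over $n\geq0$ of the Frobenius characteristics of
$\prod_i\HH_{p,n}(\eps t_i)$. Dividing (F3) for $K_{p+n}$ by (F3) for
$K_p$, we find
\[ F=\prod_{d\geq1}\sum_{k\geq0}\frac{z_d^k}{d^kk!}
\prod_{j=0}^{k-1}\Phi_{d,d}(\eps jd). \]
The plethystic exponential $\Exp$ has inverse
$\Log=\sum_j\frac{\mu(j)}j\psi_j\log$, where $\psi_j$ is the Adams
operation \cite{GK}. We have $\psi_jz_d=z_{jd}$, and $\psi_j$ sends the
coefficients of $\Phi_{d,d}$ to those of $\Phi_{jd,d}$. So Lemma
\ref{trees}(a), with $c=\eps d$ and $z=\eps z_d$, gives
$\Log F=\sum_nL_n$.

The operation $\Log$ preserves virtual characters. By Theorem
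\ref{positive}, $\sum L_n^+$ is therefore the character of a genuine
representation $U$. Let $U_0$ and $U_1$ be its parts of even and odd
degree in $t$, so that $F=\Exp(U_0+\eps U_1)$. After replacing $t$ by
$\eps t$, the series $F$ becomes the character of $\operatorname{Sym}U$ if
$\eps=1$, and of $\operatorname{Sym}U_0\otimes\bigwedge U_1$ if $\eps=-1$.
Thus $\prod_i\HH_{p,n}(t_i)$ is the character of a representation of
$\GL_m\times S_p\times S_n$. Now apply Lemma \ref{equiv} and Proposition
\ref{reduction}.
\end{proof}

\subsection{The rank}
Fix $n\geq2$; the case $n=1$ of Theorem \ref{positive} is clear. From now
on $\ell\geq2$ is a divisor of $n$ and $k=n/\ell$. A term of $L_n$, $R_n$
or $\Theta_{\ell,k}$ has \emph{rank} $\rho$ if its weight is $n-1+\rho$.
We prove Theorem \ref{positive} one rank at a time. An irreducible
character of $S_n$ is bounded in absolute value by its degree. So in any
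given rank, or any given rank and degree in $t$, it is sufficient to prove
\begin{equation}\label{goal}
\sum_{\ell\geq2}|\Theta_{\ell,k}|\preceq R_n .
\end{equation}

Regard $R_k(\Phi_\ell;c)$ as a polynomial in $c$ and the $w_r$. To obtain
$\Theta_{\ell,k}$, one replaces each monomial
$c^\beta w_{r_1}\cdots w_{r_T}$ by a sign times
\[ \sum_{\ell'\mid d\mid\ell}\mu(\ell/d)d^\beta
=\ell^\beta\prod_{\substack{q\mid\ell/\ell'\\ q\text{ prime}}}
(1-q^{-\beta}),\qquad \ell'=\operatorname{lcm}(r_1,\dots,r_T). \]
Call this number the \emph{multiplicity} of the monomial. It lies between
$0$ and $\ell^\beta$, and it vanishes if $\beta=0$ and $\ell'\neq\ell$. In
particular $\Theta_{\ell,1}=0$ unless $\ell$ is squarefree.

\begin{lemma}\label{gamma}
Let $c^\beta w_{r_1}\cdots w_{r_T}$ have nonzero multiplicity. Put
$j=\beta+T$ and
\[ \gamma=(\ell-1)(\beta-1)+\delta_{r_1}+\dots+\delta_{r_T}. \]
Then its coefficient has rank $\beta+\gamma$. We have $j\geq1$, and $j=1$
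only for the monomials $c$ and $w_\ell$, which have $\gamma=0$. If
$\ell=2$ then $\gamma=j-1$. If $\ell\geq3$ then $\gamma\geq2j-2$.
\end{lemma}

\begin{proof}
The coefficient of $u^aw_{r_1}\cdots w_{r_T}$ in $\Phi_\ell$ has weight
$\ell a+\sum\delta_{r_i}$. With \eqref{monomial} this gives the rank. Of
the other claims, only the last one for $j\geq2$ needs an argument. The
number $\gamma+\ell-1$ is a sum of $j$ integers, each at least $\ell/2$
and hence at least $2$. One of them exceeds $\ell/2$, since otherwise
$\beta=0$ and $\ell'=2$. So two of them add up to at least $\ell+1$.
\end{proof}

In particular there are no terms of negative rank.

\section{Rank zero}\label{sec4}

Let $\zeta$ be a primitive $\ell$-th root of unity, and let
$\alpha=(1,\zeta,\dots,\zeta^{n-1})$. Write $\partial s_\lambda$ for the
derivative of $s_\lambda(x_1,\dots,x_n)$ with respect to $x_1$. Put
$S_\lambda(q)=s_\lambda(1,q,\dots,q^{n-1})$ and
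$[\ell]=1+q+\dots+q^{\ell-1}$. The positivity argument in the next lemma
is a known one; compare Haiman \cite{Ha} and Reiner, Stanton and White
\cite{RSW}.

\begin{lemma}\label{sieve}
Suppose that $|\lambda|\equiv-1\pmod\ell$. Then $S_\lambda/[\ell]$ is a
polynomial with nonnegative integer coefficients, and $S_\lambda/[n]$
takes the value $-\zeta\,\partial s_\lambda(\alpha)$ at $\zeta$.
Consequently $|\partial s_\lambda(\alpha)|\leq s_\lambda(1^n)/n$.
\end{lemma}

\begin{proof}
Let $q\neq1$ be an $\ell$-th root of unity. Multiplication by $q$ permutes
$1,q,\dots,q^{n-1}$, and $q^{|\lambda|}\neq1$, so $S_\lambda(q)=0$. Hence
$[\ell]$ divides $S_\lambda$. Up to a shift, $S_\lambda$ is a character of
$\mathrm{SL}_2$, so it is symmetric and unimodal. Therefore
$S_\lambda/[\ell]=(1-q)S_\lambda/(1-q^\ell)$ has nonnegative coefficients
up to the middle, and by symmetry throughout.

By homogeneity, the partial derivative of $s_\lambda$ at $\alpha$ in the
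variable $x_{a+1}$ is $\zeta^{-2a}\partial s_\lambda(\alpha)$. So
l'H\^opital's rule gives the value
\[ \partial s_\lambda(\alpha)\,
\frac{\sum_{a<n}a\zeta^{-a}}{\sum_{a<n}a\zeta^{a}}
=\partial s_\lambda(\alpha)\,\frac{\zeta-1}{\zeta^{-1}-1}
=-\zeta\,\partial s_\lambda(\alpha). \]
The value of $S_\lambda/[\ell]$ at $\zeta$ is $k$ times this, and its
modulus is at most the value $s_\lambda(1^n)/\ell$ at $1$.
\end{proof}

\begin{proposition}\label{rankzero}
Theorem \ref{positive} holds in rank zero.
\end{proposition}

\begin{proof}
We examine the coefficient of $s_{\lambda'}(t)$ in rank zero, where
$|\lambda|=n-1+j$ with $j\geq0$. By Lemma \ref{trees}(c) and
\eqref{cauchy}, its value in $R_n$ is
\begin{equation}\label{maintree}
\frac1n\,s_\lambda(1^n)\binom{n-1+j}{j}P^j .
\end{equation}
By Lemma \ref{gamma}, the rank zero part of $\Theta_{\ell,k}$ comes from
the monomial $w_\ell$ alone. It equals
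\[ \frac{\mu(\ell)}k\,[u^{k-1}w]\prod_i(1+wt_i^{\ell-1}+yt_i^\ell)^k,
\qquad y=u+\eps P_\ell+\eps wP. \]
Put $y_0=(-1)^{\ell-1}$. At $x=\alpha$, the left side of \eqref{cauchy} is
$\prod_i(1+y_0t_i^\ell)^k$. Differentiation in $x_1$ multiplies it by
$\sum_it_i/(1+t_i)$. The terms of $t/(1+t)$ whose exponent is $-1$ modulo
$\ell$ add up to $-y_0t^{\ell-1}/(1+y_0t^\ell)$. By homogeneity, the
coefficient we want in $\Theta_{\ell,k}$ is therefore
\begin{equation}\label{errortree}
\begin{aligned}
&-\mu(\ell)\,y_0^{k+\eta}\,\partial s_\lambda(\alpha)
 \binom{k-1+\eta}{\eta}(\eps P_\ell)^\eta &&\text{if } j=\ell\eta,\\
&\phantom{-}\mu(\ell)\,y_0^{k+\eta}\,s_\lambda(\alpha)
 \binom{k+\eta}{\eta}\eps P\,(\eps P_\ell)^\eta &&\text{if } j=\ell\eta+1,
\end{aligned}
\end{equation}
and zero otherwise. The same computation shows that the numbers
$\partial s_\lambda(\alpha)$ and $s_\lambda(\alpha)$ in \eqref{errortree}
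do not depend on the choice of $\zeta$.

\smallskip
\noindent{\bf Case 1}\quad $j\leq1$. Let $f=S_\lambda/[n]$ if $j=0$, and
$f=qS_\lambda$ if $j=1$. By Lemma \ref{sieve}, $f$ has nonnegative integer
coefficients, so it is a character of the group of $n$-th roots of unity.
The primitive $\ell$-th roots of unity have sum $\mu(\ell)$. Hence
\eqref{maintree}, \eqref{errortree} and Lemma \ref{sieve} show that our
coefficient in $L_n^+$ is
\[ \frac{P^j}n\sum_{\ell k=n}(-\eps)^{n-k}z_\ell^k
\sum_{\zeta\text{ of order }\ell}f(\zeta), \]
where $\ell=1$ is included. This is $P^j$ times the characteristic of the
representation of $S_n$ induced from $f$, twisted by the sign character
when $\eps=1$.

\smallskip
\noindent{\bf Case 2}\quad $j\geq2$. Now $\eta\geq1$. Use Lemma
\ref{sieve} and $|s_\lambda(\alpha)|\leq s_\lambda(1^n)$. The absolute
value of either line of \eqref{errortree} is then at most \eqref{maintree}
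times
\[ (\ell\eta+1)\binom{k+\eta}{k}\Big/\binom{n+\ell\eta}{n}
=\prod_{1<i\leq n,\ \ell\nmid i}\frac{i}{i+\ell\eta}
\leq\prod_{1<i\leq n,\ \ell\nmid i}\frac{i}{i+\ell}. \]
For $\ell=2$ the last product is $3/(n+1)$. For $\ell\geq3$ the factors
with $i\equiv2\pmod\ell$ show that it is at most $2/(n+2)$. There are at
most $\lfloor n/3\rfloor$ divisors $\ell\geq3$, and together they give
less than $2/3$. So the total is at most $1$ when $n$ is odd or $n\geq8$.
For $n=2,4,6$ it is at most $1$, $14/15$, $13/14$. This proves
\eqref{goal}.
\end{proof}

\section{Positive rank}\label{sec5}

Put $N=n-k=(\ell-1)k$. We compare $\Theta_{\ell,k}$ with $R_n$ one
monomial of $R_k$ at a time. On both sides that monomial is multiplied by
products of $N$ further factors $g_a$.

\subsection{An upper bound}
Let $\omega$ be a word of length $T$ in the letters $r$. Let $w^\omega$ be
the product of the $w_r$ and $\delta(\omega)$ the sum of the $\delta_r$,
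taken over its letters. Let $o(\omega)$ be the number of distinct
rearrangements of $\omega$. Put $\kappa_T=2^{T-1}$ if $\ell\geq3$ and
$T\geq1$, and $\kappa_T=1$ otherwise.

\begin{lemma}\label{upper}
$\displaystyle\big|[u^aw^\omega]\Phi_\ell\big|\preceq o(\omega)\,\kappa_T
\binom{a+T}{T}\,g_a\,B_{\ell-1}\big((\ell-1)a+\delta(\omega)\big)$.
\end{lemma}

\begin{proof}
{\bf Case 1}\quad $\ell=2$. Here $\Phi_2=\prod_i(1+wt_i+yt_i^2)$ with
$y=u+\eps P_2+\eps wP$. For $\lambda=(q+b,q)$, the coefficient of
$s_{\lambda'}(t)$ is $y^q[x^b](1-wx+yx^2)^{-1}$. Taking absolute values of
the coefficients of $u^aw^T$, we may bound it by
\[ \big(P(P+w)+u\big)^q\;[x^b]\sum_{i\geq0}
\frac{u^ix^{2i}}{\big((1+Px)(1-(P+w)x)\big)^{i+1}}, \]
where the sum is the expansion of $(1-wx-(P^2+wP+u)x^2)^{-1}$. Replacing
$1+Px$ by $1-Px$ can only increase the coefficients.

After this, the coefficient of $u^i$ in the second factor is the
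coefficient of $u^iv^i$ in $h_b(P+u,P+w+v)$. The coefficient of $u^i$ in
the first factor is at most that of $u^iv^i$ in $((P+u)(P+w+v))^q$. So the
coefficient of $u^a$ in the product is at most that of $u^av^a$ in
$s_\lambda(P+u,P+w+v)$. Summing over $\lambda$ with \eqref{cauchy} gives
the bound $g_a\sum_T\binom{a+T}Tg_{a+T}w^T$.

\smallskip
\noindent{\bf Case 2}\quad $\ell\geq3$. The coefficient is a sum over
integers $h\geq0$ and factorizations $w^\omega=w^{\omega'}w^{\omega''}$
into two monomials, of degrees $T'$ and $T''$. With $b=a+T''+h$, the
corresponding term is
\[ \pm\frac{b!}{a!\,T''!\,h!}\,o(\omega'')\,m_\nu(t)\,P_\ell^h
\prod_{r\text{ in }\omega''}P_{\ell/r}. \]
Here $m_\nu$ is a monomial symmetric function, and $\nu$ has $b$ parts
equal to $\ell$ and one part $\delta_r$ for each letter of $\omega'$.

By \cite{ER}, the coefficient of $s_\lambda$ in $m_\nu$ is a signed count
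of special rim hook tabloids of shape $\lambda$ and type $\nu$. Such a
tabloid is determined by the sequence of its hook lengths, so there are at
most $\binom{b+T'}{T'}o(\omega')$ of them. Only partitions $\lambda$
dominated by $\nu$ occur, and each of these occurs in $e_{\nu'}$. By Lemma
\ref{balance}, $e_{\nu'}\preceq e_be_{x_1}\cdots e_{x_{\ell-1}}$, where
$(x_i)$ is the decreasing balanced sequence with sum
$(\ell-1)b+\delta(\omega')$. Our term is thus bounded by
\begin{equation}\label{term}
o(\omega)\,I(\omega')\binom{a+T}{T}\binom{a+T+h}{h}\,
e_be_{x_1}\cdots e_{x_{\ell-1}}P^{\ell(b-a)-\delta(\omega'')},
\end{equation}
where $I(\omega')=\binom T{T'}o(\omega')o(\omega'')/o(\omega)$ is the
number of sets of positions in $\omega$ whose letters give $w^{\omega'}$.

Let $(y_i)$ be the decreasing balanced sequence of length $\ell-1$ with
sum $(\ell-1)a+\delta(\omega)$. The sequence $(x_i-y_i)$ is balanced, and
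its sum is $(\ell-1)(b-a)-\delta(\omega'')\geq(\ell-1)h$. So
$x_i-y_i\geq h$, and
\[ \prod_i\binom{x_i}{y_i}\geq\prod_i\binom{y_i+h}{h}
\geq\binom{\sum y_i+h}{h}\geq\binom{a+T+h}{h}. \]
Expand $g_ag_{y_1}\cdots g_{y_{\ell-1}}$ by the definition of the $g$'s.
We have shown that \eqref{term} is at most
$o(\omega)I(\omega')\binom{a+T}T$ times the term indexed by
$(b,x_1,\dots,x_{\ell-1})$. This index determines $b$ and
$\delta(\omega')$. At most $\kappa_T$ sets of positions have a given value
of $\delta(\omega')$, since adding or removing the first position changes
that value. The lemma follows.
\end{proof}

Fix a monomial $c^\beta\phi_{a_1}\cdots\phi_{a_k}$ of $R_k(\Phi;c)$ and an
integer $\gamma\geq0$. By Lemma \ref{upper}, the contribution of this
monomial to $\Theta_{\ell,k}$ in rank $\beta+\gamma$ has absolute value at
most $g_{a_1}\cdots g_{a_k}X$, where
\begin{equation}\label{X}
X=\sum_{\omega_1,\dots,\omega_k}
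\operatorname{mult}(c^\beta w^{\omega_1\cdots\omega_k})
\prod_{v=1}^k\kappa_{T_v}\binom{a_v+T_v}{T_v}
B_{\ell-1}\big((\ell-1)a_v+\delta(\omega_v)\big).
\end{equation}
The sum is over words $\omega_v$, of lengths $T_v$, with
$\sum\delta(\omega_v)=\gamma-(\ell-1)(\beta-1)$. Each term of $X$ is a
multiple of a product of $N$ factors $g_a$ with index sum $N+\gamma$. Call
the sum of the numerical coefficients the \emph{mass} of $X$. To estimate
it we use the identity
\begin{equation}\label{vandermonde}
\sum_{T_1+\dots+T_k=T}\ \prod_v\binom{a_v+T_v}{T_v}
=\binom{2k-2+\beta+T}{T},
\end{equation}
which follows from \eqref{monomial}.

\subsection{A lower bound}
In Lemma \ref{trees}(b), the subtree of a vertex consists of that vertex
and its descendants. Consider the plane trees with $n$ vertices which have
a subtree with exactly $k$ vertices, and call the rightmost such subtree
the \emph{base}. The factors of the other $N$ vertices depend on the base
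only through $k$. Hence these trees contribute a product $R_kM$, and
$R_n\succeq R_kM$. Let $M_\gamma$ be the part of $M$ of weight $N+\gamma$.

For $\gamma=qN+i$ with $0\leq i\leq N$, put
\[ W(\gamma)=\big(k(k+1)\cdots(n-1)\big)^q\;e_i(k,k+1,\dots,n-1). \]

\begin{lemma}\label{lower}
$M_\gamma$ contains $W(\gamma)B_N(N+\gamma)$. In addition it contains
\begin{itemize}
\item[(i)] $\binom N2\,g_0B_{N-1}(N)$, if $\gamma=0$ and $N\geq2$;
\item[(ii)] $N(N-1)W(\gamma)\,g_qg_{q+1}^{N-2}g_{q+2}$, if $\gamma=qN>0$
and $N\geq2$;
\item[(iii)] $2(k+1)(k-1)(k-2)\,g_0B_{N-1}(N+1)$, if $\ell=2$, $k\geq3$
and $\gamma=1$;
\item[(iv)] $68\,g_0g_2g_3$, if $\ell=2$, $k=3$ and $\gamma=2$.
\end{itemize}
\end{lemma}

\begin{proof}
If the $N$ vertices form a path above the base, they contribute
$\prod_{j=k}^{n-1}\sum_{b\geq1}j^{b-1}g_b$. This gives the first claim. It
also gives (ii), since $j/j'+j'/j\geq2$.

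For the rest we use trees in which one of the $N$ vertices has two
children, and we take the factor $g_2$ there. For (i), put the base on the
right branch. There is one new leaf, and the other $N-2$ vertices can be
distributed among three paths in $\binom N2$ ways.

For (iii) and (iv), attach the new leaf directly, on either side, to one
of $k-1$ vertices on a path above the base. Choose another vertex of this
path. It has at least $k$ descendants if it is below the branching, and at
least $k+2$ if it is above. Taking $g_2$ at that vertex gives (iii).
Taking $g_3$ gives $2(3^2+5^2)=68$ in (iv).
\end{proof}

By Newton's inequalities, $W$ is log-concave on each interval
$[qN,(q+1)N]$, and $W(\gamma+N)=W(N)W(\gamma)$. This gives the following
principle.
\begin{itemize}
\item[$(*)$] Let $y^N\leq W(N)$. If $Cy^\gamma\leq W(\gamma)$ holds at
$\gamma_0$ and at the least multiple of $N$ not below $\gamma_0$, then it
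holds for all $\gamma\geq\gamma_0$.
\end{itemize}
Pairing $j$ with $n-1+k-j$ and using Maclaurin's inequality, we also have,
for $N\geq2$,
\begin{equation}\label{Wbound}
W(N)\geq\big(k(n-1)\big)^{N/2},\qquad W(2)\geq\binom N2k(n-1).
\end{equation}

Say that $\ell$ \emph{costs at most $x$} in rank $\rho$ if
$X\preceq xM_\gamma$ for all monomials and all $\gamma$ with
$\beta+\gamma=\rho$. In that case $|\Theta_{\ell,k}|\preceq xR_n$ in rank
$\rho$. We have two tests for $X\preceq xM_\gamma$, both consequences of
Lemma \ref{balance}.
\begin{itemize}
\item[(T1)] The mass of $X$ is at most $xW(\gamma)$.
\item[(T2)] One of the terms (i)--(iv) is $W'Z$, where $Z$ is a product of
$g$'s. The mass of $X$ is at most $x(W(\gamma)+W')$, and the products in
$X$ which are not $\preceq Z$ have mass at most $xW(\gamma)$.
\end{itemize}
In (i), (iii) and (iv), every product containing $g_0$ is $\preceq Z$. In
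(ii), every product other than $g_{q+1}^N$ is $\preceq Z$.

\subsection{Cycles of length two}

\begin{proposition}\label{two}
In each positive rank, $\ell=2$ costs at most $1$ if $k\leq2$. It costs at
most $1/2$ if $k\geq3$, except that for $k=3$ in rank one it costs at most
$15/28$.
\end{proposition}

\begin{proof}
Here $N=k$, and the terms of $X$ are
$2^\beta\prod_v\binom{b_v}{a_v}g_{b_v}$ with $b_v\geq a_v$. When $b=a$,
the factor $2^\beta$ is replaced by $2^\beta-1$. Pascal's rule gives
\begin{equation}\label{three}
2^{a-1}\binom ba\leq3^{b-1}\qquad(b\geq1).
\end{equation}

If $k=1$, then $X=g_{\gamma+1}=M_\gamma$. If $k=2$, then
\[ M=\sum_{b,b'\geq1}3^{b-1}2^{b'-1}g_bg_{b'}
+\sum_{b\geq2}\big(h_{b-2}(2,3)+h_{b-2}(1,3)\big)g_bg_0 . \]
The last coefficient is $2$ for $b=2$, and at least $3^{b-1}$ for
$b\geq3$. The monomials are $c^{a-1}\phi_a\phi_0$, and the term $g_1g_0$
has multiplicity zero. So $X\preceq M_\gamma$ term by term, by
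\eqref{three} and a direct check of $g_2g_0$.

Let $k\geq3$. By \eqref{vandermonde}, the mass of $X$ is at most
$v_{\gamma+1}$, where
\[ v_j=\max_{\beta+T=j}2^\beta\binom{2k-2+j}{T}. \]
The products without $g_0$ have mass at most $v_\gamma$: choose $v$ with
$a_v=0$, and lower $b_v$ by one. For $j\geq3$ we have $v_{j+1}\leq yv_j$
with $y=\max(3,(k+1)/2)$. This follows from Pascal's rule when
$\beta\geq1$, and directly when $\beta=0$.

If $\gamma=0$, then $\beta=1$, and $X$ is a single product containing
$g_0$, with coefficient $1$. Use (T2) with (i).

If $\gamma=1$, use (T2) with (iii). We have $W(1)=k(3k-1)/2$ and
$v_1=2k-1\leq W(1)/2$. For $k\geq4$ we have
$v_2=k(2k-1)\leq(k+1)(k-1)(k-2)$. For $k=3$ we have $W(1)+W'=28$, and the
mass is at most $15$ if $\beta=0$ and at most $12$ otherwise.

Let $\gamma\geq2$. For $k\geq5$ we have
$2v_3=2\binom{2k+1}3\leq\binom k2k(2k-1)\leq W(2)$. Also
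$5y^2\leq k(2k-1)$ and $\binom k2\leq5^{(k-2)/2}$, so
$2v_3y^{k-2}\leq W(k)$ by \eqref{Wbound}. By $(*)$, (T1) applies for all
$\gamma\geq2$. For $k=3$ we have $v_2=15$, $v_3=42$, $v_4=112$. For $k=4$
we have $v_3=84$. In both cases $y=3$, and we get the following bounds.
\[
\begin{array}{c|ccccccc|ccccc}
 &\multicolumn{7}{c|}{k=3}&\multicolumn{5}{c}{k=4}\\
\gamma&2&3&4&5&6&7&9&2&3&4&5&8\\ \hline
\text{mass}&42&112&336&1008&3024&9072&81648&84&252&756&2268&61236\\
W&47&60&720&2820&3600&43200&216000&179&638&840&18480&705600
\end{array}
\]
By the table and $(*)$, (T1) applies with $x=1/2$ unless $(k,\gamma)$ is
$(3,2)$, $(3,3)$, $(3,6)$ or $(4,4)$. In the first case use (T2) with
(iv), since $15\leq47/2$ and $42\leq(47+68)/2$. In the other three cases
$\gamma=qk$, and we use (T2) with (ii). By \eqref{monomial} and
\eqref{three}, the product $g_{q+1}^k$ has coefficient at most
$3^{q(k-1)}$. This is $9$, $81$ and $27$ respectively, so both conditions
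of (T2) hold.
\end{proof}

\subsection{Longer cycles}

\begin{lemma}\label{mass}
If $\ell\geq3$ and $\gamma\geq2$, then $X$ has mass at most
$(2k-1)n^{\gamma/2}$.
\end{lemma}

\begin{proof}
Consider the concatenations $\omega=\omega_1\cdots\omega_k$ which occur in
\eqref{X} with nonzero multiplicity. They all have the same value of
$\delta(\omega)$. If this value is zero, then $\beta\geq2$, $k\geq2$ and
$\gamma=(\ell-1)(\beta-1)$, and the mass is at most
$\ell^\beta\leq3(2\ell)^{\gamma/2}$.

Otherwise let $T\geq1$ be their greatest length, and put $j=\beta+T$.
Delete the last letter of each word. The resulting words are distinct.
None is a prefix of another, because a sum of two numbers $\delta_r$
exceeds any single one. There are at most $\ell/2$ letters, hence at most
$(\ell/2)^{T-1}$ words. By \eqref{vandermonde}, the mass is at most
\begin{equation}\label{massbound}
\ell^\beta\,(\ell/2)^{T-1}\,2^{T-1}\binom{2k-2+j}{T}
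=\ell^{j-1}\binom{2k-2+j}{T}.
\end{equation}
The binomial coefficient is at most $(2k-1)k^{j-1}$. For $k=1$ it equals
$1$, since $\beta=0$. For $k\geq2$ use induction on $j$, with Pascal's
rule when $T<j$, and the inequality $(2k-2+j)/j\leq k$ when $T=j\geq2$.
Finally $j-1\leq\gamma/2$ by Lemma \ref{gamma}.
\end{proof}

\begin{proposition}\label{long}
In each positive rank, the divisors $\ell\geq3$ together cost at most $1$
if $n$ is odd, nothing if $n=2$ or $4$, and at most $1/2$ if $n\geq6$ is
even. For $n=6$ in rank one they cost at most $1/3$.
\end{proposition}

\begin{proof}
In rank one, Lemma \ref{gamma} leaves only the monomial $c$, so $k\geq2$
and $\gamma=0$. Then $X$ is a single product containing $g_0$, with
coefficient at most $\ell-1\leq N/2$. By (i), $\ell$ costs at most
$1/(N-1)$. There are at most $n/3-1$ such divisors, and $N\geq2n/3$. So
the total is less than $1/2$, and it is at most $1/3$ for $n=6$.

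In higher rank $\gamma\geq2$, and we distinguish four cases. Recall that
$\ell=n$ costs nothing unless $n$ is squarefree, which settles $n=4$.

\smallskip
\noindent{\bf Case 1}\quad $n\geq10$. We claim that
$N(2k-1)n^{\gamma/2}\leq W(\gamma)$. Then each $\ell$ costs at most
$1/N\leq3/(2n)$, and there are at most $n/3$ of them. By $(*)$ it is
enough to take $\gamma=2$ and $\gamma=N$. The first case follows from
\eqref{Wbound}, since $N\geq7$.

The second case says that $Q(n,k)=W(N)/(Nn^{N/2})$ is at least $2k-1$.
This expression makes sense whether or not $k$ divides $n$. It increases
with $n$ for $N\geq7$, because
$Q(n+1,k)/Q(n,k)\geq\frac78n/\sqrt{3(n+1)}>1$. For $k=1,2,3$ the number
$Q(10,k)$ exceeds $1.2$, $4.5$, $8$. For $k\geq4$, \eqref{Wbound} gives
$Q(3k,k)\geq(11k/12)^k/(2k)\geq2k$.

\smallskip
\noindent{\bf Case 2}\quad $n=3,5,7$. There is one letter, and
$\gamma=(n-1)(T-1)$. The mass is $2^{T-1}$, while
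$W(\gamma)=((n-1)!)^{T-1}$.

\smallskip
\noindent{\bf Case 3}\quad $n=8,9$. Only $(\ell,k)=(4,2)$ and $(3,3)$
matter, and $N=6$. At $\gamma=2$ and $\gamma=6$, the bound of Lemma
\ref{mass} divided by $W(\gamma)$ is $24/295$ and $1536/5040$ for $n=8$.
It is $45/445$ and $3645/20160$ for $n=9$. Apply $(*)$.

\smallskip
\noindent{\bf Case 4}\quad $n=6$. We show that $\ell=3$ costs at most
$3/10$ and $\ell=6$ at most $1/5$.

For $\ell=3$ the number $\gamma$ is even, and the mass is at most
$3\cdot6^{\gamma/2}$. At $\gamma=2,6,8$ its ratio to $W(\gamma)$ is at
most $18/71$, $648/8520$, $3888/14400$. By $(*)$ only $\gamma=4$ remains.
There $W(4)=120$, the mass is at most $108$, and \eqref{X} shows that
$g_2^4$ has coefficient at most $6$. Use (T2) with (ii).

For $\ell=6$ the numbers $\delta_r$ are $3,4,5$, and
$\delta(\omega)=\gamma+5$. By \eqref{massbound} the mass is at most
$6^{\lfloor(\gamma+2)/3\rfloor}$. At $\gamma=2,3,4$ the ratios are at most
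$6/85$, $6/225$, $36/274$. At $\gamma=5$ the words correspond to $5+5$ and
the three orderings of $3+3+4$. So the mass is at most $2+3\cdot4=14$,
while $W(5)=120$. For $\gamma\geq6$ apply $(*)$ to
$5\cdot6^{(\gamma+2)/3}$, using $W(6)=1800$ and $W(10)=14400$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
By Propositions \ref{two} and \ref{long}, the costs add up to at most $1$
in every positive rank; for $n=6$ in rank one, note that $15/28+1/3<1$.
This proves \eqref{goal} in positive rank. Rank zero is Proposition
\ref{rankzero}.
\end{proof}

The proof of Theorem \ref{main} is now complete.

\section{Other properties}\label{sec6}

\subsection{A converse}
No larger class of graphs closed under induced subgraphs satisfies Theorem
\ref{main}(a).

\begin{corollary}
A graph is chordal if and only if $\HH(G')$ is a totally positive
representation of $\Aut(G')$ for each of its induced subgraphs $G'$.
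\end{corollary}

\begin{proof}
Induced subgraphs of chordal graphs are chordal. Conversely, if $\HH(G')$
is totally positive, then taking dimensions and applying \cite{ASW} shows
that $\chi_{G'}$ has only real roots. The chromatic polynomial
$(x-1)^n+(-1)^n(x-1)$ of an $n$--cycle has nonreal roots for $n\geq4$.
\end{proof}

\subsection{Koszul duals and pure braids}
The matroid of a chordal graph is supersolvable, so the algebra $\HH(G)$
is Koszul. Its Koszul dual $\HH(G)^!$ satisfies
$\HH(G)^!(t)\,\HH(G)(-t)=1$ over the representation ring; see \cite{ARS}.

\begin{corollary}
If $G$ is chordal, then $\HH(G)^!$ is a totally positive representation of
$\Aut(G)$.
\end{corollary}

\begin{proof}
By the two Jacobi--Trudi identities, the determinant of shape $\lambda$
for $\HH(G)^!$ equals the determinant of shape $\lambda'$ for $\HH(G)$.
\end{proof}

For $G=K_n$ and $D=2$, the dual is the algebra of horizontal chord
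diagrams on $n$ strands, which is the associated graded algebra of the
group algebra of the pure braid group \cite{Ko}. Its dimensions are
Stirling numbers of the second kind. In particular, its graded pieces
satisfy the inclusions of Theorem \ref{main}(c) as representations of
$S_n$. This consequence already uses minors of $\HH(K_n)$ of unbounded
size.

\begin{remark}
The actions of $\GL_m$ are obtained from characters, and we do not know a
canonical construction of them. The reduced algebras called $B_n$, $D_n$
and $M_n$ in \cite{MMPR} are not covered by our theorem.
\end{remark}

\section{Examples}\label{sec7}

\begin{exa}
Let $G$ be a tree and $D=2$. Then $\HH(G)=\bigwedge\C^{E(G)}$, and the
action of $\GL_m$ is the evident one on
$\HH(G)^{\otimes m}=\bigwedge(\C^m\otimes\C^{E(G)})$.
\end{exa}

\begin{exa}
Let $G=K_4$ and $D=2$. On the classes $1^4$, $21^2$, $2^2$, $31$, $4$,
formula (F3) gives the characters
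\[ \HH^1=(6,2,2,0,0),\qquad \HH^2=(11,1,-1,-1,-1),\qquad
\HH^3=(6,0,-2,0,0). \]
The minor of size three and shape $(2,2,2)$ is
$(\HH^2)^3-2\HH^1\HH^2\HH^3+(\HH^3)^2$. Its character is
$(575,1,-5,-1,-1)$, and it decomposes as
$23V_{4}+73V_{31}+47V_{22}+72V_{211}+23V_{1111}$.
\end{exa}

\begin{exa}
Let $D$ be odd and set all $P_j=0$. Then
\[ L_3=\tfrac16\,z_1^3\big(E(1)E(2)-3E(1)+2\big)
+\tfrac13\,z_3\big(E(1)E(-1)-1\big). \]
In rank zero, the coefficient of $s_2(t)$ is $(z_1^3-z_3)/3$, and that of
$s_{11}(t)$ is $(2z_1^3+z_3)/3$. They are induced from the characters $q$
and $1+q^2$ of the cyclic group of order three, as in Section \ref{sec4}.
\end{exa}

\begin{exa}
For the $4$--cycle, the groups $\HH^i$ have dimensions $1,4,6,3$. The
minor of shape $(1^7)$ has dimension $-80$, so it is not a representation.
\end{exa}

\end{document}
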